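# Geometry of 4-Dimensional Einstein Manifolds with Torus Symmetry

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

A Riemannian metric $g$ on a manifold $\mathcal M$ is called an Einstein metric if its Ricci tensor is a constant multiple of $g$. In dimension four, $g$ is called toric if the torus $\mathbb T=S^1\times S^1$ acts effectively by isometries. If $\mathcal M$ is closed and simply connected, Bochner's theorem makes the Einstein constant of a toric metric positive, and we normalize it so that $Ric=3g$. Once $\mathcal M$ is oriented, the curvature operator $Rm$ preserves the bundles $\Lambda^\pm$ of self-dual and anti-self-dual 2-forms and acts on them as $1+W^\pm$, where $W^\pm$ are the two halves of the Weyl tensor. We write $b^\pm$ for the corresponding Betti numbers, $\sigma=b^+-b^-$ for the signature, and $\chi$ for the Euler characteristic.

The classical examples are the symmetric metrics on $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$, the Page metric on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, the Chen–LeBrun–Weber metric [CLW] on $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, and the Kähler–Einstein metric on $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$. It is an old problem whether these manifolds carry other Einstein metrics. To our knowledge it has been open among toric metrics, even on $S^4$. The closest result is due to Liu [Li], who shows that toric Einstein metrics with nonnegative sectional curvature are locally symmetric. Calderbank and Singer [CS] treat the half conformally flat case. For Ricci-flat metrics, Li and Sun [LS] relate the algebraic type of $W^+$ to the topology of the action, through a reduction to harmonic maps that is lost when the Einstein constant is not zero.

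A companion problem comes from relativity. Boucher, Gibbons and Horowitz [BGH] conjectured that de Sitter space is the only static vacuum with positive cosmological constant and a single horizon, and one expects the Schwarzschild–de Sitter family to be similarly unique. For results under additional geometric hypotheses, see [Am] and [BCM].

Our monotonicity formula resembles one in Chu's study [Ch] of 3-dimensional steady Ricci solitons. Chu integrates a curvature form over the level sets of the Ricci potential, shows that the integral is monotone because the exterior derivative of the form has a sign, and then applies the Gauss equation and the Gauss–Bonnet theorem. Our potential is $f=\log\mathcal A$, where $\mathcal A$ is the area of the orbits. In [Ch] the sign is provided by a hypothesis of positive curvature. Here it has to be proved, and it appears only after a conformal change by a power of an eigenvalue of $W^+$. Such conformal changes go back to Derdziński [D]; see also Wu [W] and LeBrun [L2].

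Throughout, except in §4.2, $(\mathcal M^4,g)$ is a closed, simply connected, oriented toric Einstein manifold. In section 2 we express $W^+$ in terms of the potential. In section 3 we prove two pointwise estimates and the monotonicity formula. In section 4 we obtain the following, with no assumption on the curvature.

1. If $b^+\le1$ or $b^-\le 1$, then $g$ is one of the six metrics above. In particular, a toric Einstein metric on $S^4$ is round.
2. In all cases $3|\sigma|\le\chi$.
3. A compact, simply connected, axisymmetric static vacuum with positive cosmological constant and at most two horizons is de Sitter, Schwarzschild–de Sitter or Nariai.

We do not classify the case $b^+,b^-\geq2$, and we do not treat the conjecture of [BGH] without symmetry.

## 2 Curvature of the orbit space

We first find a closed totally geodesic surface orthogonal to the orbits and apply the Gauss–Bonnet theorem to it. We then derive the equations satisfied by $W^+$ on the orbit space.

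### 2.1 The real locus

By Orlik and Raymond [OR], the orbit space $N=\mathcal M/\mathbb T$ is a closed disc, and the action is free over its interior $N^\circ$. The boundary consists of $\chi$ vertices, which are the fixed points, and $\chi$ sides. The preimage of each closed side is a totally geodesic 2-sphere $B_j$ fixed by a circle subgroup, and these spheres generate $H_2(\mathcal M)$. Let $\mathcal M^\circ$ be the preimage of $N^\circ$, let $\xi_1,\xi_2$ generate the action, and put
$$\mathcal A=|\xi_1\wedge\xi_2|,\qquad f=\log\mathcal A .$$
Then $\mathcal A$ is continuous on $N$ and vanishes exactly on $\partial N$.

**Lemma 2.1** *There is an orientation-preserving isometric involution $\iota$ of $\mathcal M$ which reverses the orientation of each $B_j$, and whose fixed set is a closed totally geodesic surface $\Sigma$. The set $\Sigma\cap\mathcal M^\circ$ is dense in $\Sigma$ and consists of four isometric copies of $N^\circ$ orthogonal to the orbits.*

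**Proof.** For an Einstein metric the functions $*(\xi_1^\flat\wedge\xi_2^\flat\wedge d\xi_k^\flat)$ are constant [Ca]. They vanish at the fixed points, so the distribution orthogonal to the orbits is integrable. Since $N^\circ$ is simply connected,
$$\mathcal M^\circ=N^\circ\times\mathbb T,\qquad g=g_N+G_{kl}\,d\theta^kd\theta^l ,$$
with $G_{kl}$ defined on $N^\circ$. The isometry $\iota(x,\theta)=(x,-\theta)$ extends to $\mathcal M$, because the complement of $\mathcal M^\circ$ has codimension two. It preserves every orbit and conjugates each element of $\mathbb T$ to its inverse.

Let $p\in B_j$ be fixed by $\iota$; the two vertices on $B_j$ are such points. Since $d\iota$ reverses the rotation of the normal plane of $B_j$, it is a reflection on that plane. It preserves orientation, so it is also a reflection on $T_pB_j$. The assertions follow. ∎

We call $\Sigma$ the real locus. Along $\Sigma$, choose oriented orthonormal frames with $e_1,e_2$ tangent to $\Sigma$. The self-dual form $\omega=e^{12}+e^{34}$ is determined up to sign. The involution fixes $\omega$ and acts as $-1$ on its orthogonal complement in $\Lambda^+$. Hence $\omega$ is an eigenvector of $W^+$, and we may write the eigenvalues of $W^+$ as
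$$\lambda,\qquad -\tfrac{\lambda}{2}+|q|,\qquad -\tfrac\lambda2-|q| ,$$
where $W^+\omega=\lambda\omega$. The function $\lambda$ is smooth on $\Sigma$, and $|q|$ is continuous. Since $R_{1212}=R_{3434}$,
$$1+\lambda=R_{1212}+R_{1234}=K+K^\perp, \tag{2.1}$$
where $K$ and $K^\perp$ are the Gauss curvature and the normal curvature of $\Sigma$.

**Lemma 2.2** *We have $\int_\Sigma(1+\lambda)=4\pi(1-b^+)$.*

**Proof.** By Lemma 2.1, $\iota$ acts as $-1$ on $H_2(\mathcal M)$. The Lefschetz formula gives $\chi(\Sigma)=2-b^+-b^-$. The $G$-signature theorem [AS, §6] says that the normal Euler number of $\Sigma$ is the signature of $\iota$, which is $-\sigma$. Here $\Sigma$ need not be orientable. Therefore
$$\int_\Sigma K=2\pi(2-b^+-b^-),\qquad \int_\Sigma K^\perp=-2\pi(b^+-b^-).$$
Add these and use (2.1). ∎

**Lemma 2.3** *The following hold near $\partial N$.*

*(1) At a point of $\Sigma\cap B_j$ the eigenvalues of $W^+$ are $\lambda,\lambda,-2\lambda$, and the self-dual part $\mu$ of the area form of $B_j$ is an eigenvector for $-2\lambda$. In particular $|q|=\frac32|\lambda|$ there, and $\lambda,|q|$ descend to continuous functions on $N$.*

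*(2) There are $c_0,\delta>0$ such that $|\nabla\mathcal A|^2\ge c_0\mathcal A$ on $\{0<\mathcal A\le\delta\}$.*

*(3) The sides of $N$ are geodesics meeting at right angles, and the normal derivative of $\lambda$ vanishes on them.*

**Proof.** The circle fixing $B_j$ rotates $\Lambda^+$ about $\mu$. Hence $W^+$ is a multiple of the identity on $\mu^\perp$. Since $\iota$ reverses $\mu$ and fixes $\omega$, we have $\omega\in\mu^\perp$. This proves (1).

Near a vertex, normal coordinates identify the action with the standard one on $\mathbb C^2$, and $\Sigma$ with the real plane $\{(x,y)\}$. Thus $\mathcal A$ is $|xy|$ times a smooth positive function on $\Sigma$. Near any other boundary point it is $|y|$ times such a function, where $y=0$ is the side. This proves (2).

Finally, the element of order two in the circle fixing $B_j$ acts on $\Sigma$ as a reflection in $\Sigma\cap B_j$ and preserves $\lambda$. Together with the model at a vertex, this gives (3). ∎

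### 2.2 The potential and the Weyl tensor

On $\mathcal M^\circ$, choose an oriented invariant orthonormal coframe in which $e^1,e^2$ are pulled back from $N^\circ$ and $e^3,e^4$ are combinations of $d\theta^1,d\theta^2$. Put
$$\zeta=e^1+ie^2,\qquad \vartheta=e^3+ie^4,\qquad \Omega=\zeta\wedge\vartheta .$$
The forms $\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ are an orthogonal basis of $\Lambda^+$. We define the complex function $q$, whose modulus appeared above, by
$$W^+\Omega=-\tfrac\lambda2\,\Omega-q\,\bar\Omega .$$
Since $e^{34}=\pm\mathcal A\,d\theta^1\wedge d\theta^2$, there are real 1-forms $a,b$ and complex functions $\beta,\beta'$ on $N^\circ$ such that
$$d\zeta=ia\wedge\zeta,\qquad d\vartheta=(\tfrac12df+ib)\wedge\vartheta+\tfrac12(\beta\bar\zeta+\beta'\zeta)\wedge\bar\vartheta. \tag{2.2}$$

For a function $u$, define $\partial u$ and $\bar\partial u$ by $du=\frac12(\partial u\,\zeta+\bar\partial u\,\bar\zeta)$. Put $\eta=\partial f$ and $\gamma=a+b$. For the frame-dependent quantities, $\partial$ and $\bar\partial$ are defined in the same way from the covariant differentials
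$$D\eta=d\eta+ia\eta,\qquad D\beta=d\beta-i(a+2b)\beta,\qquad Dq=dq-2i\gamma q,$$
extended by conjugation and the Leibniz rule. Then $|\eta|=|\nabla f|$, and $\partial\bar\partial u=\Delta u$ is the Laplacian of $N$.

**Proposition 2.4** *On $N^\circ$ we have*
$$d\gamma=(1+\lambda)\,e^{12},\qquad 1+\lambda=|\beta|^2-\tfrac14|\eta|^2, \tag{2.3}$$
$$\Delta f=-|\eta|^2-6,\qquad \bar\partial\beta=2q-\bar\eta\beta, \tag{2.4}$$
$$\bar\partial\lambda=2q\bar\beta-\tfrac32\lambda\bar\eta,\qquad \partial q=\tfrac32\lambda\beta-\tfrac12\eta q. \tag{2.5}$$
*In particular, $\Delta\mathcal A=-6\mathcal A$.*

**Proof.** Set $\alpha=-i(\frac12\bar\eta\,\vartheta+\beta\,\bar\vartheta)$. From (2.2),
$$d\omega=df\wedge e^{34}=\operatorname{Re}(\bar\alpha\wedge\Omega),\qquad d\Omega=-\alpha\wedge\omega+i\gamma\wedge\Omega. \tag{2.6}$$
These equations determine the Levi-Civita connection on $\Lambda^+$, so $\nabla\Omega=-\alpha\otimes\omega+i\gamma\otimes\Omega$. Its curvature equations are
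$$d\gamma-\tfrac i2\,\alpha\wedge\bar\alpha=Rm(\omega),\qquad d\alpha-i\gamma\wedge\alpha=i\,Rm(\Omega). \tag{2.7}$$

We have $-\frac i2\alpha\wedge\bar\alpha=(|\beta|^2-\frac14|\eta|^2)e^{34}$, so the first equation in (2.7) is (2.3). Multiply the second equation by $i$ and compare the coefficients of $\zeta\wedge\vartheta$ and $\bar\zeta\wedge\bar\vartheta$. This gives
$$\tfrac14\Delta f+\tfrac18|\eta|^2+\tfrac12|\beta|^2=\tfrac\lambda2-1,\qquad \tfrac12\bar\partial\beta+\tfrac12\bar\eta\beta=q .$$
Together with (2.3), these yield (2.4).

Differentiating (2.7) and subtracting (2.6), we obtain the Bianchi identity
$$d(W^+\Omega)-i\gamma\wedge W^+\Omega=-\lambda\,\alpha\wedge\omega .$$
By (2.6), it can be written as
$$Dq\wedge\bar\Omega+\tfrac12\,d\lambda\wedge\Omega=(\tfrac32\lambda\alpha+q\bar\alpha)\wedge\omega .$$
The coefficients of $\zeta\wedge\bar\zeta\wedge\vartheta$ and $\zeta\wedge\bar\zeta\wedge\bar\vartheta$ are the two equations (2.5). ∎

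The second equation in (2.3) is the sum of the Gauss and Ricci equations of the flat orbits. Like Hamilton's identity $R+|\nabla f|^2=\mathrm{const}$ on a steady soliton, it expresses a curvature through first derivatives.

**Corollary 2.5** *On $N^\circ$ we have*
$$\operatorname{div}\big(\mathcal A^{-1}\nabla(\mathcal A^2\lambda)\big)=\mathcal A\,(3\lambda^2+4|q|^2). \tag{2.8}$$
*Where $\lambda\ne0$, put $\rho=|q/\lambda|$. Then*
$$\Delta\log|\lambda|=3(1+\lambda)+(9-4\rho^2)(|\beta|^2-\lambda). \tag{2.9}$$

**Proof.** Apply $\partial$ to the first equation in (2.5). By (2.4) and (2.5),
$$\Delta\lambda=3\lambda|\beta|^2+4|q|^2-3\eta q\bar\beta-\tfrac32\bar\eta\,\partial\lambda+\tfrac32\lambda|\eta|^2+9\lambda .$$
Substituting $2q\bar\beta=\bar\partial\lambda+\frac32\lambda\bar\eta$ and using (2.3), we find
$$\Delta\lambda+3\langle\nabla f,\nabla\lambda\rangle=3\lambda^2+12\lambda+4|q|^2. \tag{2.10}$$
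Since $\Delta\mathcal A=-6\mathcal A$, this is (2.8).

By (2.5), $\big|\nabla\log|\lambda|+\frac32\nabla f\big|^2=4\rho^2|\beta|^2$. Dividing (2.10) by $\lambda$ therefore gives
$$\Delta\log|\lambda|=3\lambda+12+4\rho^2\lambda-4\rho^2|\beta|^2+\tfrac94|\eta|^2 .$$
Eliminating $|\eta|^2$ by (2.3), we obtain (2.9). ∎

## 3 Weyl curvature of toric Einstein metrics

In the first two parts of this section we show that the last term of (2.9) has a sign. In the third part we combine this sign with the Gauss–Bonnet formula of Lemma 2.2.

### 3.1 The eigenvalue $\lambda$ is negative

**Theorem 3.1** *Suppose that $W^+$ does not vanish identically. Then $\lambda<0$ on all of $N$.*

**Proof.** Let $Lv=\operatorname{div}(\mathcal A^{-1}\nabla v)$. By (2.8), $\mathcal A^2\lambda$ is a subsolution of $L$ on $N^\circ$. It is continuous on $N$ and vanishes on $\partial N$. By the strong maximum principle, it is either negative on $N^\circ$ or identically zero. In the second case (2.8) gives $q\equiv0$, so $W^+\equiv0$. Hence $\lambda<0$ on $N^\circ$.

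To reach the boundary, take $c_0,\delta$ from Lemma 2.3, with $\delta\le c_0/12$, and put $C=8/c_0$. On $\{0<\mathcal A<\delta\}$,
$$L(\mathcal A^2+C\mathcal A^3)=-12\mathcal A+C\,(3|\nabla\mathcal A|^2-18\mathcal A^2)\ge0 .$$
For small $\varepsilon>0$, the subsolution
$$v=\mathcal A^2\lambda+\varepsilon(\mathcal A^2+C\mathcal A^3)$$
is nonpositive on the compact set $\{\mathcal A=\delta\}$, and it vanishes on $\partial N$. Thus $v\le0$ in between, so $\lambda\le-\varepsilon$ near $\partial N$. The theorem follows by continuity. ∎

### 3.2 The eigenvalue $\lambda$ is the smallest

**Theorem 3.2** *Suppose that $W^+$ does not vanish identically. Then $\rho\le\frac32$ on $N$. Equivalently, $\lambda$ is the smallest eigenvalue of $W^+$.*

**Proof.** By Theorem 3.1 and Lemma 2.3, $\rho$ is continuous on $N$ and equals $\frac32$ on $\partial N$. It suffices to prove the following.

**Claim.** *At a critical point of $\rho$ in $N^\circ$ with $\rho>0$,*
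$$\Delta\log\rho=(4\rho^2-9)\Big(-\lambda+\frac{4\rho^2-1}{4\rho^2}\,|\beta|^2\Big). \tag{3.1}$$

Indeed, the right-hand side is positive when $\rho>\frac32$, which is impossible at an interior maximum.

To prove the claim, rotate $e^3,e^4$ near the point so that $q/\lambda$ is real and positive. By (2.5),
$$\partial(q/\lambda)=\eta\rho+(\tfrac32-2\rho^2)\beta .$$
Write
$$\ell=\log\rho,\qquad P=\frac{3}{2\rho}-2\rho,\qquad \gamma_0=\gamma(e_1)-i\gamma(e_2).$$
Since $D(q/\lambda)=d\rho-2i\gamma\rho$, the last equation reads
$$\partial\ell-2i\gamma_0=\eta+P\beta. \tag{3.2}$$
In terms of the real 1-form $\psi=\operatorname{Re}(\beta\zeta)$, this is $d\ell+2{*\gamma}=df+P\psi$. By (2.3), $\operatorname{div}({*\gamma})=-(1+\lambda)$. At a critical point of $\rho$ we therefore have
$$\Delta\ell=2(1+\lambda)+\Delta f+P\operatorname{div}\psi .$$

Now $D\beta=d\beta+ia\beta-2i\gamma\beta$, so $\operatorname{div}\psi=\operatorname{Re}(\bar\partial\beta+2i\bar\gamma_0\beta)$. At the critical point, the conjugate of (3.2) gives $2i\bar\gamma_0=\bar\eta+P\bar\beta$. Using (2.4), we get
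$$\operatorname{div}\psi=2\lambda\rho+P|\beta|^2 .$$
Also $\Delta f=4\lambda-2-4|\beta|^2$, by (2.3) and (2.4). Hence
$$\Delta\ell=(9-4\rho^2)\lambda+(P^2-4)|\beta|^2 .$$
Since $P^2-4=(4\rho^2-9)(4\rho^2-1)/(4\rho^2)$, the claim follows. ∎

### 3.3 Total curvature of the level sets

Assume that $W^+\not\equiv0$, and fix a coframe over the whole disc $N^\circ$. For a regular value $c>0$ of $\mathcal A$, let $\mathcal S_c$ be the level set $\{\mathcal A=c\}$, oriented as the boundary of $\mathcal R_c=\{\mathcal A\ge c\}$. Define
$$\Theta(c)=\int_{\mathcal S_c}\Big(\gamma-\tfrac13\,{*d}\log|\lambda|\Big).$$
The integrand is the connection form $\gamma$ of the conformal metric $|\lambda|^{2/3}g$. The next theorem plays the role of Lemma 2.4 and the subsequent Gauss–Bonnet argument in [Ch].

**Theorem 3.3** *Suppose that $W^+$ does not vanish identically. Then we have the following.*

*(1) $\Theta$ is nonpositive and nondecreasing, and $\Theta(c)\to\pi(1-b^+)$ as $c\to0$. More precisely,*
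$$\int_N(9-4\rho^2)(|\beta|^2-\lambda)=3\pi\,(b^+-1). \tag{3.3}$$

*(2) $b^+\ge1$, and $b^+=1$ if and only if $W^+$ has eigenvalues $\lambda,\lambda,-2\lambda$ at every point.*

**Proof.** By Stokes' theorem, (2.3) and (2.9),
$$\Theta(c)=\int_{\mathcal R_c}\Big(1+\lambda-\tfrac13\Delta\log|\lambda|\Big)=-\frac13\int_{\mathcal R_c}(9-4\rho^2)(|\beta|^2-\lambda).$$
By Theorems 3.1 and 3.2, $|\beta|^2-\lambda>0$ and $9-4\rho^2\ge0$. This gives the sign and the monotonicity.

By Theorem 3.1, $\log|\lambda|$ is smooth on the closed surface $\Sigma$, so its Laplacian integrates to zero. Lemmas 2.1 and 2.2 now give
$$\lim_{c\to0}\Theta(c)=\frac14\int_\Sigma(1+\lambda)=\pi(1-b^+).$$
This proves (1). The left-hand side of (3.3) is nonnegative, and it vanishes exactly when $\rho\equiv\frac32$. This proves (2). ∎

## 4 Classification

We use three known results.

**(H)** (Hitchin; see [Be, Theorem 13.30].) A closed Einstein 4-manifold with positive scalar curvature and $W^+\equiv0$ is homothetic to the round $S^4$ or to $\mathbb{CP}^2$ with the Fubini–Study metric.

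**(D)** (Derdziński [D].) Suppose that $g$ is Einstein and that $W^+$ has eigenvalues $\lambda,\lambda,-2\lambda$ with $\lambda<0$ everywhere. Put $u=(24|W^+|^2)^{1/6}$. Then $u^2g$ is locally Kähler with scalar curvature $u$, and its Kähler form spans the simple eigenspace of $W^+$.

**(L)** (LeBrun [L1].) An Einstein metric that is Hermitian on a compact complex surface is Kähler–Einstein, or is homothetic to the Page metric or the Chen–LeBrun–Weber metric.

### 4.1 Closed toric Einstein manifolds

**Theorem 4.1** *Suppose that $(\mathcal M^4,g)$ is a closed, simply connected Einstein manifold with an effective isometric action of $S^1\times S^1$. Assume that $b^+\le1$ or $b^-\le1$. Then, up to scaling and isometry, $g$ is one of the following:*

*(1) the round metric on $S^4$;*

*(2) the Fubini–Study metric on $\mathbb{CP}^2$;*

*(3) the product of two equal round metrics on $S^2\times S^2$;*

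*(4) the Page metric on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$;*

*(5) the Chen–LeBrun–Weber metric on $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$;*

*(6) the Kähler–Einstein metric on $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$.*

**Proof.** Orient $\mathcal M$ so that $b^+\le1$. If $W^+\equiv0$, then (H) gives (1) or (2).

Otherwise, Theorem 3.3 shows that $b^+=1$ and that (D) applies on all of $\mathcal M$. Since $\mathcal M$ is simply connected, the simple eigenspace of $W^+$ is a trivial line bundle, and $g$ is Hermitian for a global complex structure. By (L), either we are in case (4) or (5), or $g$ is Kähler–Einstein.

In the last case $\mathbb T$ preserves the Kähler form, so $\mathcal M$ is a toric del Pezzo surface. These surfaces are $\mathbb{CP}^1\times\mathbb{CP}^1$ and the blow-ups of $\mathbb{CP}^2$ at up to three general points. Matsushima's obstruction [Be, Chapter 11] excludes the blow-ups at one and two points. On the other three surfaces the Kähler–Einstein metric is unique up to automorphisms [BM]. This gives (2), (3) or (6). ∎

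**Corollary 4.2** *The list in Theorem 4.1 contains every closed, simply connected toric Einstein 4-manifold with $b_2\le3$. There is no toric Einstein metric on a connected sum of two or more copies of $\mathbb{CP}^2$, or on $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $k\ge4$.*

Applying the Gauss–Bonnet theorem to the spheres $B_j$ gives a restriction for all Betti numbers. For self-dual orbifolds, a bound of this kind on self-intersections appears in [CS].

**Theorem 4.3** *Suppose that $(\mathcal M^4,g)$ is a closed, simply connected toric Einstein manifold with $Ric=3g$. Then each invariant sphere satisfies*
$$\operatorname{area}(B_j)\le2\pi\,(2-|B_j\cdot B_j|).$$
*Therefore $|B_j\cdot B_j|\le1$, and $3|\sigma|\le\chi$.*

**Proof.** Let $K_j$ and $K_j^\perp$ be the Gauss curvature and the normal curvature of $B_j$. Lemma 2.3 and Theorem 3.1 give $K_j+K_j^\perp=1-2\lambda\ge1$. Reversing the orientation of $\mathcal M$ gives $K_j-K_j^\perp\ge1$. Integrating over $B_j$ proves the area estimate, and hence $|B_j\cdot B_j|\le1$.

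Let $w_1,w_2$ be the oriented weights of a generic generator of the action at a fixed point. By Bott's residue formula [Bo], this point contributes $w_1/w_2+w_2/w_1$ to $p_1(\mathcal M)=3\sigma$. The two terms are its contributions to the self-intersections of the two spheres through it. Thus $3\sigma=\sum_jB_j\cdot B_j$, and this sum has $\chi$ terms. ∎

The Hitchin–Thorpe inequality gives only $3|\sigma|\le2\chi$. Equality holds in Theorem 4.3 for the metrics (2) and (6).

### 4.2 Static metrics with positive cosmological constant

A static triple $(X^3,h,V)$ is a compact connected Riemannian 3-manifold with boundary, together with a function that is positive in the interior, vanishes on the boundary, and satisfies
$$\nabla^2V=V(Ric-3h),\qquad\Delta V=-3V .$$
The boundary components are called horizons. They are totally geodesic, and $|\nabla V|$ is a positive constant $\kappa_j$ on each of them. The classical examples are the following.

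- De Sitter: the round hemisphere, with $V$ the height function.
- Nariai: $h=\frac13(ds^2+g_{S^2})$ on $[0,\pi]\times S^2$, with $V=\sin s$.
- Schwarzschild–de Sitter: $h=V^{-2}dr^2+r^2g_{S^2}$, with $V^2=1-r^2-2m/r$ and $0<m<3^{-3/2}$.

**Theorem 4.4** *Suppose that $(X^3,h,V)$ is a simply connected static triple with $k$ horizons, and that $h$ admits an effective isometric circle action. Then, up to a constant factor in $V$, we have the following.*

*(1) If $k=1$, the triple is de Sitter.*

*(2) If $k=2$, the triple is Nariai or Schwarzschild–de Sitter.*

**Proof.** The circle action preserves $V$, since $V$ is a first Dirichlet eigenfunction. The metric $g=h+V^2dt^2$ satisfies $Ric=3g$. Let $\mathcal M$ be obtained from $X\times S^1$ by collapsing the circles over $\partial X$. The horizons are spheres, so $\mathcal M$ is a closed, simply connected $\mathbb T$-manifold with $\chi=2k$. Hence $N$ is a $2k$-gon.

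The metric $g$ may have cone singularities along the horizons. However, $h+\kappa_j^{-2}V^2dt^2$, with $t$ of period $2\pi$, is smooth near the $j$-th horizon [BGH]. This rescaling of $t$ multiplies $\mathcal A$ by a constant and leaves $g_N$, $\lambda$, $|q|$ and $|\beta|$ unchanged. The construction of $\iota$ and Lemma 2.3 use smoothness only near one boundary point of $N$ at a time. So they remain valid, and so do Corollary 2.5 and Theorems 3.1 and 3.2.

The reflection $t\mapsto-t$ reverses orientation, so it exchanges $W^+$ and $W^-$ and shows that $K^\perp=0$. By (2.1), Lemma 2.3(3) and the Gauss–Bonnet theorem for the polygon $N$,
$$\int_N(1+\lambda)=2\pi-2k\cdot\frac\pi2=\pi(2-k).$$
If $W^+\equiv0$, this forces $k=1$. Then $g$, and hence $h$, has constant curvature 1, and $X$ is a hemisphere.

If $W^+\not\equiv0$, integrate (2.9) over $N$. The boundary term vanishes by Lemma 2.3(3), and we obtain
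$$\int_N(9-4\rho^2)(|\beta|^2-\lambda)=3\pi(k-2).$$
The integrand is nonnegative, so $k\ge2$. This proves (1).

Now let $k=2$, so that $\rho\equiv\frac32$. Then (D) applies to both orientations with the same function $u$. The metric $\tilde g=u^2g$ is Kähler for two complex structures of opposite orientation. It is therefore locally a product of surfaces, with parallel plane fields $\mathcal D_1$ and $\mathcal D_2$.

The reflection $t\mapsto-t$ preserves this pair of plane fields. A reflection in a hyperplane cannot exchange two complementary planes, so $\partial_t$ lies in one of them, say $\mathcal D_1$. Then $\mathcal D_1\cap TX$ is a parallel line field for $u^2h$. By Lemma 2.3(1) it is normal to the horizons. Since $X$ is simply connected, it follows that
$$(X,u^2h)=([0,s_0]\times S^2,\ ds^2+g_2),\qquad \tilde g=ds^2+\varphi(s)^2dt^2+g_2,$$
where $g_2$ is a smooth metric on $S^2$.

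By (D), $u$ is the scalar curvature of $\tilde g$. Thus $u=2K_1(s)+2K_2$, where $K_1$ and $K_2$ are the Gauss curvatures of the two factors. Since $u^{-2}\tilde g$ is Einstein, the tensor $\widetilde{Ric}+2u^{-1}\tilde\nabla^2u$ is a multiple of $\tilde g$. Restricting it to $S^2$ shows that $\nabla K_2$ is a conformal vector field. The Kazdan–Warner identity [KW], applied to this field, gives $\int_{S^2}|\nabla K_2|^2=0$.

Hence $g_2$ is round, and $u$ and $V$ depend only on $s$. The triple is spherically symmetric, and (2) follows from Birkhoff's theorem. ∎

**Remark.** Dias, Gibbons, Santos and Way [DGSW] found axisymmetric static solutions with three horizons numerically. This indicates that the bound on $k$ in Theorem 4.4 is optimal.
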